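\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Xb}{\overline{X}}

\begin{document}

\title{Bounds for the complexity of hyperbolic 3--manifolds in towers of covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that the volume bound for the complexity of a hyperbolic 3--manifold need not become sharp in large covers. Every orientable hyperbolic 3--manifold of finite volume outside the commensurability class of the figure-eight knot complement has an exhaustive tower of finite covers in which all triangulations exceed the volume bound by a fixed factor. It follows that complexity is not asymptotic to a multiple of volume as the injectivity radius tends to infinity. It also follows that the growth rate of integral simplicial volume depends on the tower, for every closed hyperbolic 3--manifold. This answers the fixed price question of Frigerio, L\"oh, Pagliantini and Sauer in the negative.
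\end{abstract}

\maketitle

\section{Introduction}

The complexity $c(M)$ of a 3--manifold is the least number of tetrahedra from which it can be assembled. Upper bounds come from constructions, and the difficulty lies in proving lower bounds. Exact values are known for some infinite families. These include certain lens spaces \cite{JRT} and the products $\Sigma_g\times I$ of a closed surface of genus $g\ge1$ with an interval, for which Jaco, Johnson, Spreer and Tillmann \cite{JJST} obtain $10g-4$. For hyperbolic manifolds, the basic tool is Thurston's \emph{volume bound}
$$c(M)\ \ge\ \vol(M)/v_3,$$
where $v_3$ is the volume of the regular ideal tetrahedron. The right hand side is the simplicial volume $\|M\|$.

Since Milnor and Thurston \cite{MT}, it has been natural to ask what happens to such bounds in finite covers. By \cite{JJST}, a connected $d$--fold cover of $\Sigma_g\times I$ has complexity $10d(g-1)+6$. So in \emph{every} tower of covers the complexity per sheet tends to $10(g-1)$, which is the simplicial volume \cite{BFP}. Closed surfaces of positive genus behave in the same way. For hyperbolic 3--manifolds there are two results in the same direction. Francaviglia, Frigerio and Martelli \cite{FFM} found closed examples for which the volume bound is as nearly sharp as one likes. Frigerio, L\"oh, Pagliantini and Sauer \cite{FLPS} showed that every closed hyperbolic 3--manifold has covers whose \emph{integral} simplicial volume $\|\cdot\|_\Z$ is as close to the volume bound, in ratio, as one likes. Moreover, Betti numbers per sheet are known to have the same limit in all towers whose injectivity radius tends to infinity \cite{Luck,ABB}. One might therefore expect that volume governs complexity once the injectivity radius is large.

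In this paper, we show that it does not. Call a tower $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ of finite covers \emph{exhaustive} if each essential loop in $M$ has a closed lift to only finitely many $M_j$. For closed hyperbolic $M$, this means that the injectivity radius of $M_j$ tends to infinity. Our main result (Theorem~\ref{thm:main}) states that \emph{if the orientable, finite volume hyperbolic 3--manifold $M$ is not commensurable with the figure-eight knot complement, then there are $\delta>0$ and an exhaustive tower with}
$$c(M_j)\ \ge\ (1+\delta)\,\vol(M_j)/v_3\qquad\text{\emph{for all} } j.$$
When $M$ is closed, the same bound holds for $\|M_j\|_\Z$. In the excluded commensurability class there are manifolds with no such tower. The covers we construct are not regular, and the constant $\delta$ is not effective.

Two consequences are derived in Section~\ref{sec:applications}.

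$\blacktriangleright$ Among closed hyperbolic 3--manifolds, the ratio $c(M)/\vol(M)$ has no limit as the injectivity radius tends to infinity. As far as we know, no sequence with injectivity radius tending to infinity was previously known to stay a definite factor above the volume bound.

$\blacktriangleright$ Every closed hyperbolic 3--manifold has two exhaustive towers in which integral simplicial volume grows at different rates. Hence its integral foliated simplicial volume takes different values on different free actions of the fundamental group. Whether this can happen for an aspherical manifold is the analogue of Gaboriau's fixed price problem posed in \cite[Question~1.13]{FLPS}.

The proof has three parts. Section~\ref{sec:cycles} shows that a triangulation close to the volume bound resembles the regular ideal tessellation of $\HH$ near most points. It therefore defines an almost equivariant map from the sheets of the cover to the space of such tessellations. This is a version, for integral cycles in varying covers, of the analysis of efficient cycles by Jungreis \cite{Jun}; see also \cite{FGM}, where the figure-eight class plays the same exceptional role. Section~\ref{sec:graphs} shows that a tower of random graphs admits only degenerate maps of this kind. For a single random graph this follows from an entropy inequality due to Bowen \cite{Bow} and Backhausz and Szegedy \cite{BS}. The main new point is to control a whole tower, in which small errors could accumulate over the levels. To do so we combine the entropy inequality with a drift argument in the manner of Eskin and Margulis \cite{EM} and Benoist and Quint \cite{BQ}, and with a use of expansion suggested by work of Ab\'ert and Elek \cite{AE}. Section~\ref{sec:towers} builds these graphs into covers of $M$, using the theorems of Agol \cite{Agol} and Wise \cite{Wise} and the reflection trick of Scott \cite{Scott} and Haglund \cite{Hag}.

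\section{Preliminaries}

\subsection{Complexity}

All 3--manifolds are connected and oriented. A \emph{hyperbolic 3--manifold} is a quotient $M=\Gamma\backslash\HH$ by a torsion-free lattice $\Gamma$ in $G=\mathrm{PSL}_2(\mathbb{C})$. Triangulations are semi-simplicial, as in \cite{JJST}, and are taken to be ideal if $M$ has cusps. The complexity $c(M)$ is the least number of tetrahedra in a triangulation. For closed $M$, the \emph{integral simplicial volume} $\|M\|_\Z$ is the least $\ell^1$--norm of an integral singular cycle representing the fundamental class. Triangulations and cycles lift to covers, so both quantities, divided by volume, are non-increasing in a tower.

\subsection{Geodesic cycles}

A \emph{geodesic cycle of size $t$} for $M=\Gamma\backslash\HH$ is a family $\mathcal S$ of oriented geodesic tetrahedra, on which $\Gamma$ acts freely with $t$ orbits, together with a $\Gamma$--invariant pairing of their faces. The tetrahedra may be degenerate or repeated, and may have ideal vertices. We require that
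\begin{enumerate}
\item[(a)] paired faces have the same vertices and opposite boundary orientations;
\item[(b)] at almost every point of $\HH$, the positively oriented tetrahedra containing the point outnumber the negatively oriented ones by exactly one.
\end{enumerate}
Lifting and straightening a triangulation with $t$ tetrahedra gives a geodesic cycle of size $t$; here (b) says that the straightening map has degree one. See \cite[Chapter~6]{Thu}, \cite[\S2]{FFM} and, for ideal triangulations, \cite{NY}. The same holds for an integral fundamental cycle of norm $t$, once cancelling faces have been paired.

Let $\tau(M)$ be the least size of a geodesic cycle. By (b), the signed volumes of the $t$ orbits sum to $\vol(M)$. Hence
\begin{equation}\label{eq:tau}
\vol(M)/v_3\le\tau(M)\le c(M),\qquad\text{and}\qquad \tau(M)\le\|M\|_\Z\ \text{ if $M$ is closed.}
\end{equation}

Fix a regular ideal tetrahedron $\Delta$. We use the following standard fact \cite[\S2]{FFM}: if the volumes of geodesic tetrahedra $\sigma_n$ tend to $v_3$, then there are $g_n\in G$ such that the vertices of $g_n^{-1}\sigma_n$ converge, in the closed ball $\overline{\HH}$, to those of $\Delta$.

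\subsection{The space of regular tessellations}

Repeated reflection in the faces of $\Delta$ tessellates $\HH$; we call the copies of $\Delta$ \emph{tiles}. Let $\Lambda<G$ be the group of orientation preserving symmetries of this tessellation. Any element of $G$ taking a tile to a tile lies in $\Lambda$. The group $\Lambda$ is a lattice containing the figure-eight knot group with finite index.

Let $X=G/\Lambda$. A right invariant Riemannian metric $d_G$ on $G$ induces a complete metric $d$ on $X$. We have $s\exp(v)x=\exp(\Ad(s)v)\,sx$, so each $s\in G$ acts on $X$ by a bi-Lipschitz map with derivative $\Ad(s)$. Also $d(x,sx)\le d_G(1,s)$ for all $x$.

Let $\Xb=X\cup\{\infty\}$ be the one-point compactification, and fix a metric $\rho$ on it. The inclusion $(X,d)\to(\Xb,\rho)$ is uniformly continuous. The space $\Prob(\Xb)$ of probability measures is compact and metrisable in the weak topology.

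\subsection{Asymptotically equivariant maps}

Finite sets carry the uniform probability measure. Let a finitely generated group act on finite sets $Y_n$, and by homeomorphisms on a compact metric space $\Omega$. Maps $f_n\colon Y_n\to\Omega$ are \emph{asymptotically equivariant} if, for each group element $s$, the distance between $f_n(sy)$ and $sf_n(y)$ tends to zero in probability. It suffices to check this for generators. Any weak limit of the distributions of the $f_n$ is then an invariant measure.

We write $H(\,\cdot\mid\cdot\,)$ for conditional Shannon entropy, and $H_\mu(\kappa)$ for the entropy of a finite partition $\kappa$ with respect to a measure $\mu$.

\section{Cycles close to the volume bound}\label{sec:cycles}

\begin{lemma}[Local tessellations]\label{lem:local}
Let $M_n=\Gamma_n\backslash\HH$ be hyperbolic 3--manifolds such that $v_3\tau(M_n)/\vol(M_n)\to1$. Then there are Borel maps $\Phi_n\colon\Gamma_n\backslash G\to X$ with the following properties, where $u$ is distributed according to normalised Haar measure on $\Gamma_n\backslash G$.
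\begin{enumerate}
\item The distributions of $\Phi_n(u)$ are tight.
\item For each $g\in G$, the distance $d(\Phi_n(ug),g^{-1}\Phi_n(u))$ tends to zero in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S_n$ be a geodesic cycle of size $t_n=\tau(M_n)$. The signed volumes are at most $v_3$, and their average tends to $v_3$. So there are $\varepsilon_n\to0$ such that all but $o(t_n)$ orbits consist of \emph{big} tetrahedra, meaning those of signed volume at least $v_3-\varepsilon_n$. Call a tetrahedron \emph{$k$--big} if all tetrahedra reached from it by at most $k$ face pairings are big. For fixed $k$, all but $o(t_n)$ orbits are $k$--big, since each tetrahedron has four faces.

Let $m(p)$ be the number of tetrahedra containing the point $p$. Then $m\ge1$ almost everywhere and $\int_{M_n}m\le v_3t_n$. Hence
\begin{equation}\label{eq:mult}
\int_{M_n}(m-1)=o(\vol(M_n)).
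\end{equation}

For each big $\sigma$ choose $g_\sigma\in G$, equivariantly under $\Gamma_n$, so that the vertices of $g_\sigma^{-1}\sigma$ tend to those of $\Delta$, uniformly in $\sigma$, as $n\to\infty$. Suppose the big tetrahedra $\sigma$ and $\sigma'$ are paired along a face. Then $g_\sigma^{-1}g_{\sigma'}$ takes three points near distinct vertices of $\Delta$ to three other such points. An unbounded sequence in $G$ has a subsequence converging to a constant, locally uniformly away from one point of $\overline{\HH}$. So the elements $g_\sigma^{-1}g_{\sigma'}$ remain bounded as $n\to\infty$. By (a), $\sigma$ and $\sigma'$ lie on opposite sides of their common face. Any limit of these elements therefore takes $\Delta$ to the adjacent tile across the corresponding face, and so lies in $\Lambda$. Induction on $k$ now gives the following.

\smallskip
$(*)$ If $\sigma$ is $k$--big and the tile $\Delta'$ is at most $k$ steps from $\Delta$, then there is a big $\sigma'$ with $g_\sigma^{-1}g_{\sigma'}=e\lambda$, where $\lambda\in\Lambda$ takes $\Delta$ to $\Delta'$, and $e\to1$ uniformly as $n\to\infty$ with $k$ fixed. In particular, $g_\sigma^{-1}\sigma'$ contains any given compact subset of the interior of $\Delta'$ once $n$ is large.
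\smallskip

Put $x_n(p)=g_\sigma\Lambda$ if $m(p)=1$ and $p$ lies in the big tetrahedron $\sigma$. Extend $x_n$ arbitrarily to a $\Gamma_n$--equivariant Borel map $\HH\to X$. Fix $o\in\HH$ and define $\Phi_n(u)=u^{-1}x_n(uo)$, which depends only on $\Gamma_nu$.

Scale Haar measure on $G$ so that $h\mapsto ho$ pushes it to volume, and fix $g\in G$ and $\varepsilon>0$. Choose a compact set $E\subset G$ of measure at least $(1-\varepsilon)v_3$ such that, for all $h\in E$, the point $ho$ is interior to $\Delta$ and $hgo$ is interior to some tile. Finitely many tiles occur, and they lie within some number $k$ of steps from $\Delta$.

For large $n$ we have $g_\sigma Eo\subset\sigma$ for all big $\sigma$. As $\sigma$ runs over representatives of the $k$--big orbits, the sets $g_\sigma E$ therefore cover a point $u$ of $\Gamma_n\backslash G$ at most $m(uo)$ times. By \eqref{eq:mult}, they cover a proportion at least $1-\varepsilon-o(1)$ of this space. Also by \eqref{eq:mult}, we have $m(uo)=m(ugo)=1$ with probability $1-o(1)$.

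Let $u=g_\sigma h$ satisfy all these conditions. Then $uo\in\sigma$, and $ugo$ lies in a tetrahedron $\sigma'$ given by $(*)$. Hence
$$\Phi_n(u)=h^{-1}\Lambda,\qquad \Phi_n(ug)=g^{-1}h^{-1}e\Lambda .$$
Since $h$ lies in the compact set $E$, $e\to1$, and $\varepsilon$ is arbitrary, both assertions follow.
\end{proof}

\begin{proposition}[Maps on the sheets]\label{pro:sheets}
Let $\Gamma\backslash\HH$ be a hyperbolic 3--manifold, and let $M_n=\Gamma_n\backslash\HH$ be finite covers with $v_3\tau(M_n)/\vol(M_n)\to1$. Then there are asymptotically $\Gamma$--equivariant maps $f_n\colon\Gamma/\Gamma_n\to\Xb$ whose distributions converge, along a subsequence, to a measure $\mu$ with $\mu(\{\infty\})=0$.
\end{proposition}

\begin{proof}
Let $B\subset G$ be a compact ball that injects into $\Gamma\backslash G$. For $h\in B$ define
$$f_{n,h}(\gamma\Gamma_n)=h\,\Phi_n(\gamma^{-1}h).$$
Fix $s\in\Gamma$. Choose $y=\gamma\Gamma_n$ and $h,h'\in B$ independently and uniformly, and put $u=\Gamma_n\gamma^{-1}h'$ and $g=(h')^{-1}s^{-1}h$. The law of $(u,g)$ is bounded by a constant, independent of $n$, times the product of normalised Haar measure on $\Gamma_n\backslash G$ with Haar measure on a fixed compact subset of $G$. By Lemma~\ref{lem:local}(2) and dominated convergence, the distance between
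$$f_{n,h}(sy)=h\,\Phi_n(ug)\qquad\text{and}\qquad sf_{n,h'}(y)=hg^{-1}\Phi_n(u)$$
tends to zero in probability. Combining this with the case $s=1$ shows that the same is true of the distance between $f_{n,h}(sy)$ and $sf_{n,h}(y)$.

By Lemma~\ref{lem:local}(1), there are compact sets $Q_k\subset X$ such that $f_{n,h}(y)\notin Q_k$ with probability at most $4^{-k}$, for all $n$ and all $k\ge1$. Consider two functions of $h$. The first is $\sum_k2^k\,\mathbb P_y(f_{n,h}(y)\notin Q_k)$, whose mean is at most $1$. The second is the sum of $\E_y\,\rho(f_{n,h}(sy),sf_{n,h}(y))$ over a finite generating set of $\Gamma$, whose mean tends to zero. By Markov's inequality there is $h_n$ at which each is at most three times its mean. The maps $f_n=f_{n,h_n}$ are asymptotically equivariant, and their distributions are tight in $X$.
\end{proof}

\section{A tower of random graphs}\label{sec:graphs}

Throughout this section, $F<G$ is a discrete free group with basis $a,b$. A finite $F$--set is viewed as a 4--regular graph, with an edge from $z$ to $sz$ for $s=a,b$. Let $T=\frac14(a+a^{-1}+b+b^{-1})$ be the averaging operator.

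\subsection{The tower}

\begin{lemma}[Iterated random lifts]\label{lem:tower}
There are finite transitive $F$--sets $Z_j$, with $Z_0$ a point, and equivariant maps $Z_j\to Z_{j-1}$, such that for all $j\ge1$:
\begin{enumerate}
\item $Z_j$ has no cycle of length at most $j$;
\item $T$ has norm at most $0.95$ on the functions of mean zero on $Z_j$;
\item if $y\in Z_j$ is uniform and $z$ is its image in $Z_{j-1}$, then every map $\ell\colon Z_j\to\{1,\dots,j\}$ satisfies
$$3H(\ell(y)\mid z)\ \le\ H(\ell(y),\ell(ay)\mid z)+H(\ell(y),\ell(by)\mid z)+1/j .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Given $Z=Z_{j-1}$, let $F$ act on $Z\times\{1,\dots,N\}$ by $s(z,k)=(sz,\pi_{z,s}(k))$ for $s=a,b$, where the $\pi_{z,s}$ are independent uniform permutations. We show that, as $N\to\infty$, condition (1) holds with probability bounded away from zero, while (2) and (3) hold with probability tending to one.

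(1) A fixed configuration over $Z$ with $v$ vertices and $e$ edges has $(1+o(1))N^{v-e}$ labelled copies in expectation. A union of distinct cycles that are not pairwise disjoint has $e>v$. So only disjoint cycles contribute to the limiting factorial moments of the number of cycles of length at most $j$, and this number converges to a Poisson variable.

(2) Friedman \cite{Fri} proved the following for a random lift of a fixed connected graph. With probability tending to one, all eigenvalues on functions of mean zero in each fibre have modulus at most $\sqrt{\lambda_0r_0}+o(1)$, where $\lambda_0$ is the largest eigenvalue of the graph and $r_0$ is the spectral radius of its universal cover. Here $\lambda_0=4$ and $r_0=2\sqrt3$, and $\frac14\sqrt{8\sqrt3}<0.94$. The other eigenvalues are those of $Z$, so (2) follows by induction. It implies transitivity.

(3) For a labelling $\ell$, let $p_z$ be the distribution of $\ell(y)$ on the fibre over $z$, and let $p_{z,s}$ be that of $(\ell(y),\ell(sy))$. The number of possible systems of such distributions is polynomial in $N$. Fix one of them. There are at most $\exp(N\sum_zH(p_z))$ labellings with the given $p_z$. For each, Stirling's formula shows that $\pi_{z,s}$ produces the given $p_{z,s}$ with probability
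$$\exp\big(N(H(p_{z,s})-H(p_z)-H(p_{sz}))+O(\log N)\big).$$
So the expected number of labellings with this system is at most
$$\exp\Big(N\sum_{z}\big(H(p_{z,a})+H(p_{z,b})-3H(p_z)\big)+O(\log N)\Big).$$
If the system violates (3), this is at most $\exp(-N|Z|/j+O(\log N))$. Summing over systems proves the claim.
\end{proof}

\subsection{Invariant measures on the space of tessellations}

The next two lemmas express opposite features of the action of $F$ on $X$. The generators distort small sets by a bounded amount, but on average they separate nearby points.

\begin{lemma}[Partitions of bounded conditional entropy]\label{lem:partitions}
There is a constant $C$ with the following property. For each probability measure $\mu$ on $X$ there are finite Borel partitions $\kappa_m$ of $\Xb$, whose cells have $\mu$--null boundaries and $\rho$--diameters tending uniformly to zero, such that $H_\mu(s^{-1}\kappa_m\mid\kappa_m)\le C$ for $s=a,b$.
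\end{lemma}

\begin{proof}
Let $L$ bound the Lipschitz constants of $a$ and $b$, and let $R$ bound $d_G(1,a)$ and $d_G(1,b)$. Fix $x_0\in X$ and put $A_t=\{x: t<d(x_0,x)\le t+R\}$. Let $\eta=1/m$ and $t\ge m$.

Choose a maximal $\eta$--separated subset of the closed ball of radius $t$ about $x_0$. Use it to partition this ball into cells, each contained in the ball of radius $2\eta$ about its own point of the subset. The rest of $\Xb$ forms one further, \emph{outer}, cell. With generic choices of $t$ and of the radii of the small balls, all boundaries are $\mu$--null. Call the partition $\kappa_m$.

Separated points lift to separated points of $G$, where we can compare volumes. This gives constants $C_1,C_2$, independent of $m$ and $t$, with two properties. First, $\log|\kappa_m|\le C_1t$. Second, a ball of radius $2L\eta$ meets at most $C_2$ cells.

If $x$ lies in a given inner cell, there are thus at most $C_2$ possibilities for the cell of $sx$. If $x$ lies in the outer cell but not in $A_t$, then $sx$ lies in the outer cell. Hence
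$$H_\mu(s^{-1}\kappa_m\mid\kappa_m)\le\log C_2+\log2+C_1t\,\mu(A_t).$$
Since $\int_0^\infty\mu(A_t)\,dt\le R$, we may choose a generic $t\ge m$ with $t\mu(A_t)\le1$.
\end{proof}

\begin{lemma}[Mass on the diagonal]\label{lem:diagonal}
Let $\mu$ be an $F$--invariant probability measure on $X$. There is $\beta>0$ such that every $F$--invariant probability measure $\lambda$ on $X\times X$ with marginals $\mu$ and with $\int\rho\,d\lambda\le\beta$ gives the diagonal mass greater than $1/2$.
\end{lemma}

\begin{proof}
Choose five conjugates $g_1,\dots,g_5\in F$ of a loxodromic element of $F$, with distinct repelling fixed points. Each $\Ad(g_k)$ has eigenvalues $\zeta,1,\zeta^{-1}$, with $|\zeta|>1$. View $v\in\mathfrak{sl}_2(\mathbb C)$ as a holomorphic vector field on the Riemann sphere. Its component in the $\zeta$--eigenspace of $\Ad(g_k)$ vanishes exactly when $v$ vanishes at the repelling point of $g_k$. A non-zero field has at most two zeros. By compactness, for every unit vector $v$ at least three of these five components are bounded below by a uniform positive constant. Therefore
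$$\sum_{k=1}^5\log\|\Ad(g_k^n)v\|\ \ge\ (3-2)\,n\log|\zeta|-O(1).$$
Fix $n$ so that this is at least $10$, and put $s_k=g_k^n$. Let $L>1$ be a bi-Lipschitz constant for all $s_k$.

Put $\varepsilon=1/(5+5\log L)$, and choose a compact set $Q\subset X$ with $\mu(X\setminus Q)\le\varepsilon$. As the derivative of $s_k$ is $\Ad(s_k)$, there is $r>0$ such that
$$\frac15\sum_k\log d(s_kx,s_kx')\ge\log d(x,x')+1$$
on the set $U=\{(x,x'):x\in Q,\ 0<d(x,x')\le r\}$. Let $V$ be the set of pairs with $x\notin Q$ or $d(x,x')>r$.

For small $t>0$, let $\varphi_t$ be the function $\log d(x,x')$, truncated so as to take values in $[\log t,\log(Lr)]$. Put $\psi_t=\frac15\sum_k\varphi_t\circ s_k-\varphi_t$. Invariance gives $\int\psi_t\,d\lambda=0$. Moreover $|\psi_t|\le\log L$ everywhere, $\psi_t=0$ on the diagonal, and $\liminf_{t\to0}\psi_t\ge1$ on $U$. Fatou's lemma gives $\lambda(U)\le\lambda(V)\log L$. So the complement of the diagonal has mass at most $(1+\log L)\lambda(V)$.

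On the pairs with $x\in Q$ and $d(x,x')>r$, the function $\rho$ has a positive lower bound $\rho_0$. Take $\beta=\varepsilon\rho_0$. Then $\lambda(V)\le2\varepsilon$, and the complement of the diagonal has mass at most $2/5$.
\end{proof}

\subsection{Descent through the tower}

\begin{proposition}[Almost equivariant maps are degenerate]\label{pro:degenerate}
Let $(j_n)$ be any sequence of indices, and let $f_n\colon Z_{j_n}\to\Xb$ be asymptotically $F$--equivariant. If the distributions of the $f_n$ converge to a measure $\mu$ with $\mu(\{\infty\})=0$, then $\mu$ has finite support.
\end{proposition}

\begin{proof}
For $i\le j_n$ and $z\in Z_i$, let $\nu_{n,z}\in\Prob(\Xb)$ be the distribution of $f_n$ on the fibre over $z$. The \emph{spread} of $f_n$ at level $i$ is
$$S_n(i)=\E_{z\in Z_i}\iint\rho\ d\nu_{n,z}\,d\nu_{n,z}.$$
Clearly $S_n(j_n)=0$. We will show that a small spread must be negligible, and that a negligible spread passes down one level. We begin with two constructions, which apply to any sequence of levels $i_n\le j_n$. Write $z(y)$ for the image in $Z_{i_n}$ of $y\in Z_{j_n}$.

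\smallskip
\emph{The limit at levels $i_n$.} For continuous $\varphi$ and $s\in F$,
$$\E_z\Big|\int\varphi\,d\nu_{n,sz}-\int\varphi\circ s\,d\nu_{n,z}\Big|\le\E_y|\varphi(f_n(sy))-\varphi(sf_n(y))|\longrightarrow0.$$
So the maps $y\mapsto(\nu_{n,z(y)},f_n(y))$ into $\Prob(\Xb)\times\Xb$ are asymptotically equivariant. Along a subsequence, they converge in distribution to a random pair $(\nu,x)$ with $F$--invariant law. The point $x$ has law $\mu$, its conditional law given $\nu$ is $\nu$, and
$$S_n(i_n)\to\E\iint\rho\,d\nu\,d\nu.$$
By Lemma~\ref{lem:tower}(2), the inequality $\operatorname{Var}(T\varphi)\le(0.95)^2\operatorname{Var}(\varphi)$ holds in the limit for continuous functions $\varphi$ of $(\nu,x)$, and hence for all square integrable ones. So the law of $(\nu,x)$ is ergodic.

\smallskip
\emph{Passing to level $i_n$.} Suppose $S_n(i_n)\to0$. For $z\in Z_{i_n}$, let $f_n'(z)$ be a point $x'$ minimising $\int\rho(x',\cdot)\,d\nu_{n,z}$. Then $\E_y\,\rho(f_n(y),f_n'(z(y)))\le S_n(i_n)\to0$. So the maps $f_n'\colon Z_{i_n}\to\Xb$ are asymptotically equivariant, their distributions converge to $\mu$, and their spreads at lower levels differ from those of $f_n$ by $o(1)$.

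\smallskip
Let $\beta$ be the constant given by Lemma~\ref{lem:diagonal} for $\mu$.

\smallskip
\emph{Claim 1. If $S_n(i_n)\le\beta$ for all $n$, then $S_n(i_n)\to0$.}

Let $(\nu,x)$ be any subsequential limit at levels $i_n$. It suffices to show that $\nu$ is almost surely a point mass. The measure $\lambda=\E[\nu\otimes\nu]$ satisfies the hypotheses of Lemma~\ref{lem:diagonal}, so it gives the diagonal mass $p>1/2$. The function $(\nu,x)\mapsto\nu(\{x\})$ is invariant and has mean $p$. By ergodicity it equals $p$ almost surely. Thus $\nu$ is carried by atoms of mass $p>1/2$, and there can be only one such atom.

\smallskip
\emph{Claim 2. If $i_n\to\infty$ and $S_n(i_n)\to0$, then $S_n(i_n-1)\to0$.}

Replacing $f_n$ by $f_n'$, we may assume $j_n=i_n$. Let $(\nu,x)$ be any subsequential limit at levels $i_n-1$. Again we show that $\nu$ is a point mass.

Let $\mathcal K$ be the class of finite Borel partitions of $\Xb$ whose cells have $\mu$--null boundaries. It is closed under joins and under the action of $F$. For $\kappa\in\mathcal K$ put $h(\kappa)=\E\,H_\nu(\kappa)$.

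Label $y\in Z_{i_n}$ by the cell $\ell(y)$ of $\kappa$ containing $f_n(y)$, and let $z$ be the image of $y$ in $Z_{i_n-1}$. Almost surely $\nu$ gives no mass to the boundaries of the cells, so $H(\ell(y)\mid z)\to h(\kappa)$. With probability tending to one, $\ell(sy)$ is the cell containing $sf_n(y)$. Hence also $H(\ell(y),\ell(sy)\mid z)\to h(\kappa\vee s^{-1}\kappa)$. As $i_n\to\infty$, Lemma~\ref{lem:tower}(3) yields
\begin{equation}\label{eq:entropy}
3h(\kappa)\le h(\kappa\vee a^{-1}\kappa)+h(\kappa\vee b^{-1}\kappa).
\end{equation}

Conditioning on $\nu$ does not increase entropy, so $h(\kappa\vee\kappa')\le h(\kappa)+H_\mu(\kappa'\mid\kappa)$ for all $\kappa,\kappa'\in\mathcal K$. For the partitions of Lemma~\ref{lem:partitions}, inequality \eqref{eq:entropy} therefore gives $h(\kappa_m)\le2C$. The cells of $\kappa_m$ have diameters tending to zero, so $H_\mu(\kappa\mid\kappa_m)\to0$ for every $\kappa\in\mathcal K$. It follows that
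$$h^*=\sup_{\kappa\in\mathcal K}h(\kappa)\le2C<\infty .$$
Taking the supremum in \eqref{eq:entropy} now gives $3h^*\le2h^*$, whence $h^*=0$. So almost surely $\nu$ is concentrated on one cell of each $\kappa_m$, and is a point mass.

\smallskip
To finish, let $i_n$ be the least level with $S_n(i_n)\le\beta$. By Claim~1, $S_n(i_n)\to0$. If $i_n\to\infty$ along a subsequence, then Claim~2 contradicts the minimality of $i_n$. So $i_n$ takes a constant value $i$ along a subsequence. The distributions of the corresponding maps $f_n'$ are supported on at most $|Z_i|$ points, and hence so is their limit $\mu$.
\end{proof}

\section{Bounds on complexity in towers}\label{sec:towers}

It remains to find an exhaustive tower of 3--manifolds in which the sheets, as a set acted on by a free subgroup, are unions of copies of $Z_j$.

\subsection{A free subgroup in general position}

For a simple graph $\mathcal G$, the right-angled Coxeter group $W(\mathcal G)$ has one generating involution for each vertex and one commutation relation for each edge. An induced subgraph defines a subgroup of the same form, and $W(\mathcal G)$ is residually finite if $\mathcal G$ is finite.

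We recall some geometry of these groups; see \cite{Hag,HW}. Let $W$ be a right-angled Coxeter group with finite generating set $I$, and write $W_J$ for the subgroup generated by $J\subset I$. The Cayley graph of $W$ is the 1--skeleton of a CAT(0) cube complex. Its \emph{walls} (hyperplanes) correspond to the conjugates of generators, and all edges crossing a given wall have the same label in $I$. A subset of $W$ is \emph{convex} if it contains the vertices of every geodesic edge path between two of its points. Cosets $gW_J$ are convex, and finitely many pairwise intersecting convex sets have a common point.

For $r\in I$, let $J(r)$ be the set of generators commuting with $r$, including $r$. The vertices adjacent to the wall through the edge $\{g,gr\}$ form the coset $gW_{J(r)}$. The stabiliser of this wall is $gW_{J(r)}g^{-1}$.

\begin{lemma}[Embedding in a semidirect product]\label{lem:embedding}
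Let $M$ be a hyperbolic 3--manifold. There are a finite index subgroup $\Gamma\le\pi_1(M)$, a free subgroup $F\le\Gamma$ of rank two, and a locally finite simple graph $\mathcal G$ with an action of $F$, such that
\begin{enumerate}
\item $F$ acts freely on the vertices of $\mathcal G$, with finitely many orbits;
\item $\Gamma$ embeds in $W(\mathcal G)\rtimes F$ by a homomorphism that is the identity on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Agol \cite{Agol} in the closed case and Wise \cite{Wise} in the cusped case, $\pi_1(M)$ is virtually the fundamental group of a compact special cube complex. By Haglund and Wise \cite{HW}, some finite index subgroup $\Gamma$ therefore embeds in a finitely generated right-angled Coxeter group $W$ so that it preserves a non-empty convex set $D\subset W$, on which it has finitely many orbits. Choose such data with the number $|I|$ of generators as small as possible.

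\smallskip
\emph{Elements that stabilise a wall.} For $g\in D$ and $J\subset I$, put $\Gamma(g,J)=\Gamma\cap gW_Jg^{-1}$. These groups fall into finitely many conjugacy classes in $\Gamma$. Two points of the convex set $D\cap gW_J$ that lie in one $\Gamma$--orbit lie in one $\Gamma(g,J)$--orbit. So $\Gamma(g,J)$ has finitely many orbits on this set. In particular it is finitely generated and undistorted in $\Gamma$, and hence geometrically finite \cite{Hru}.

By the minimality of $|I|$, the group $\Gamma(g,J)$ has infinite index in $\Gamma$ if $J\ne I$. As $\Gamma(g,J(r))$ contains $\Gamma(g,J(r)\setminus\{r\})$ with index at most two, it too has infinite index. Call the groups $\Gamma(g,J(r))$, for $g\in D$ and $r\in I$, the \emph{wall subgroups}.

Suppose $\gamma\in\Gamma$ stabilises some wall of $W$. Then $w^{-1}\gamma w\in W_{J(r)}$ for some $w\in W$ and $r\in I$. Let $g$ be the nearest point of $D$ to $w$, so that $\gamma g$ is the nearest point to $\gamma w$. Every wall separating $g$ from $\gamma g$ also separates $w$ from $\gamma w$, and so has its label in $J(r)$. Hence $\gamma$ lies in the wall subgroup $\Gamma(g,J(r))$.

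\smallskip
\emph{The choice of $F$.} Consider the geodesics of $\HH$ having both ends in the limit set of a single wall subgroup. Their unit tangent vectors project to a subset $\mathcal E$ of the unit tangent bundle of $\Gamma\backslash\HH$, invariant under the geodesic flow and under reversal. This set is closed, because the convex core of a geometrically finite subgroup maps properly to $\Gamma\backslash\HH$ and there are finitely many conjugacy classes of wall subgroups. The limit sets of the wall subgroups are nowhere dense and countable in number, so they do not cover the sphere. Thus $\mathcal E$ is a proper subset.

Closed geodesics are dense in the unit tangent bundle, so some loxodromic $\gamma_1\in\Gamma$ has its closed geodesic outside $\mathcal E$. Let $\gamma_2$ be a conjugate of $\gamma_1$ in $\Gamma$ with a different axis. For large $n$, the elements $a=\gamma_1^n$ and $b=\gamma_2^n$ freely generate a Schottky group $F$. The axis of any non-trivial element of $F$ follows a broken geodesic made of long segments on translates of the axis of $\gamma_1$, joined by segments of bounded length. If $n$ is large enough, each such axis therefore has a tangent vector so close to a translate of the axis of $\gamma_1$ that it projects outside $\mathcal E$. So no non-trivial element of $F$ lies in a wall subgroup, and $F$ acts freely on the set of walls of $W$.

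\smallskip
\emph{The reflection trick.} The group $\Gamma$ is hyperbolic relative to its cusp subgroups, and it acts properly and cocompactly on the CAT(0) cube complex spanned by $D$. The subgroup $F$ is relatively quasiconvex and meets all cusp subgroups trivially. In this situation, Sageev and Wise \cite{SW} show that $F$ acts cocompactly on a convex subcomplex; see also \cite{Hag} for closed $M$. Let $P\subset D$ be its vertex set.

Let $\mathcal G$ be the graph whose vertices are the walls crossing an edge from $P$ to $W\setminus P$, two walls being adjacent if they cross. The reflections in these walls generate a subgroup $K\le W$ naturally isomorphic to $W(\mathcal G)$, and $W$ is the disjoint union of the sets $kP$ for $k\in K$ \cite{Scott,Hag}. As $F$ preserves $P$, it normalises $K$ and meets it trivially. So $KF=K\rtimes F$, and this subgroup has finite index $|F\backslash P|$ in $W$. Replace $\Gamma$ by $\Gamma\cap KF$. Then (2) holds.

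There are finitely many $F$--orbits of edges leaving $P$, and $F$ acts freely on walls. This gives (1). It also shows that each wall in $\mathcal G$ is adjacent to only finitely many points of $P$. If two walls in $\mathcal G$ cross, then their two cosets of adjacent vertices and the set $P$ intersect pairwise. So some point of $P$ is adjacent to both walls. Hence $\mathcal G$ is locally finite.
\end{proof}

\subsection{Covers with prescribed orbits}

\begin{proposition}[Realising the tower of graphs]\label{pro:covers}
Let $M$, $\Gamma$ and $F$ be as in Lemma~\ref{lem:embedding}, and let $Z_j$ be the $F$--sets of Lemma~\ref{lem:tower}. There are finite index subgroups $\Gamma\ge\Gamma_1\ge\Gamma_2\ge\cdots$, defining an exhaustive tower of covers of $M$, such that every $F$--orbit in $\Gamma/\Gamma_j$ is isomorphic to $Z_j$.
\end{proposition}

\begin{proof}
Write $Z_j=F/F_j$ with $F_1\ge F_2\ge\cdots$. Put $K=W(\mathcal G)$ and $L=K\rtimes F$. Let $\mathcal G_j$ be the finite simple graph obtained from $F_j\backslash\mathcal G$ by deleting loops and repeated edges, and let $\pi_j\colon K\to W(\mathcal G_j)$ be the induced homomorphism. Then $\pi_j(fkf^{-1})=\pi_j(k)$ for all $f\in F_j$ and $k\in K$.

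Choose inductively a finite index normal subgroup $N_j$ of $W(\mathcal G_j)$ that contains no non-trivial element of word length at most $j$, and that maps into $N_{j-1}$ under the natural map to $W(\mathcal G_{j-1})$. The groups
$$L_j=\pi_j^{-1}(N_j)\rtimes F_j$$
form a descending chain of finite index subgroups of $L$. Put $\Gamma_j=\Gamma\cap L_j$, so that $\Gamma/\Gamma_j$ is a $\Gamma$--orbit in $L/L_j$.

Every $F$--orbit in $L/L_j$ contains a point $kL_j$ with $k\in K$. An element $f\in F$ fixes this point if and only if $(k^{-1}fkf^{-1})f\in L_j$. This forces $f\in F_j$. Conversely, if $f\in F_j$ then $\pi_j(k^{-1}fkf^{-1})=1$, and the point is fixed. So each $F$--orbit is isomorphic to $Z_j$.

We next show that each $g\in L\setminus\{1\}$ has no fixed point in $L/L_j$ when $j$ is large. If $g$ has non-trivial image in $F$, this follows from Lemma~\ref{lem:tower}(1). So let $g\in K$. Then $g$ fixes a point $fkL_j$ if and only if $\pi_j(f^{-1}gf)\in N_j$.

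Write $g$ as a word in a finite set $A$ of vertices of $\mathcal G$. As $\mathcal G$ is locally finite and the action is free, there are only finitely many $h\in F$ for which some vertex of $hA$ is equal or adjacent to a vertex of $A$. For large $j$, no non-trivial such $h$ has a conjugate in $F_j$. Then, for every $f\in F$, the subgraph induced on $f^{-1}A$ maps isomorphically onto an induced subgraph of $\mathcal G_j$. So $\pi_j(f^{-1}gf)$ is non-trivial and is no longer than $g$. For large $j$, it therefore lies outside $N_j$.

Finally, a non-trivial conjugacy class of $\pi_1(M)$ meets $\Gamma$ in finitely many conjugacy classes of $\Gamma$. By the above, it misses $\Gamma_j$ for all large $j$. So the tower is exhaustive.
\end{proof}

\subsection{The main bound}

\begin{theorem}[Bound in an exhaustive tower]\label{thm:main}
Let $M$ be an orientable hyperbolic 3--manifold of finite volume that is not commensurable with the figure-eight knot complement. Then there are $\delta>0$ and an exhaustive tower of finite covers $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ such that, for all $j$,
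$$c(M_j)\ \ge\ (1+\delta)\,\frac{\vol(M_j)}{v_3}.$$
If $M$ is closed, then also $\|M_j\|_\Z\ge(1+\delta)\|M_j\|$ for all $j$.
\end{theorem}

$\blacktriangleright$ The hypothesis holds for all closed hyperbolic 3--manifolds.

$\blacktriangleright$ It cannot be omitted. The figure-eight knot complement is made of two regular ideal tetrahedra, so all of its finite covers attain the volume bound.

$\blacktriangleright$ The constant must depend on $M$. There are closed manifolds with $v_3c(M)/\vol(M)$ arbitrarily close to $1$ \cite{FFM}, and this ratio does not increase in covers.

\begin{proof}
Let $F\le\Gamma$ and $\Gamma_j$ be given by Lemma~\ref{lem:embedding} and Proposition~\ref{pro:covers}, and put $M_j=\Gamma_j\backslash\HH$. By \eqref{eq:tau}, it suffices to show that the infimum of $v_3\tau(M_j)/\vol(M_j)$ exceeds $1$. Suppose instead that this ratio tends to $1$ along a sequence of indices $j_n$, with repetitions allowed. After passing to a subsequence, Proposition~\ref{pro:sheets} gives asymptotically $\Gamma$--equivariant maps $f_n\colon\Gamma/\Gamma_{j_n}\to\Xb$, whose distributions converge to a $\Gamma$--invariant probability measure $\mu$ on $X$.

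An atom of $\mu$ would have finite $\Gamma$--orbit. A finite index subgroup of $\Gamma$ would then lie in a conjugate of $\Lambda$, making $M$ commensurable with the figure-eight knot complement. So $\mu$ has no atoms.

Let $O\subset\Xb$ be the set of points with finite $F$--orbit; it contains $\infty$. This set is countable. Indeed, if a finite index subgroup $F'\le F$ fixes $g\Lambda$, then conjugation by $g^{-1}$ defines a homomorphism $F'\to\Lambda$. There are countably many such homomorphisms, and each determines $g$ because $F'$ has trivial centraliser in $G$. Hence $\mu(O)=0$.

We now restrict $f_n$ to a suitable $F$--orbit. For an $F$--orbit $\omega\subset\Gamma/\Gamma_{j_n}$, let $\mu_\omega$ be the distribution of $f_n$ on $\omega$, and put
$$\varepsilon_\omega=\E_{y\in\omega}\big[\rho(f_n(ay),af_n(y))+\rho(f_n(by),bf_n(y))\big].$$
All these orbits have the same size. For a uniformly chosen orbit, the mean of $\mu_\omega$ therefore tends to $\mu$, and the mean of $\varepsilon_\omega$ tends to $0$. Along a subsequence, $(\mu_\omega,\varepsilon_\omega)$ converges in distribution to a random pair whose second entry is $0$ and whose first entry has mean $\mu$. The first entry almost surely vanishes on $O$. So the support of the limiting law contains a point $(\mu',0)$ with $\mu'(O)=0$. We can then choose orbits $\omega_n$ with $\mu_{\omega_n}\to\mu'$ and $\varepsilon_{\omega_n}\to0$.

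Each $\omega_n$ is isomorphic to $Z_{j_n}$. Proposition~\ref{pro:degenerate}, applied to the restrictions of the $f_n$ to these orbits, shows that $\mu'$ has finite support. Since $\mu'$ is $F$--invariant, its support lies in $O$. This contradicts $\mu'(O)=0$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Complexity at large injectivity radius}

\begin{corollary}[No asymptotic formula]
Let $c_-$ and $c_+$ be the lower and upper limits of $v_3c(M)/\vol(M)$, taken over closed hyperbolic 3--manifolds $M$ as the injectivity radius tends to infinity. Then
$$1=c_-<c_+<\infty .$$
\end{corollary}

\begin{proof}
By \cite{FFM}, there are closed hyperbolic 3--manifolds for which the ratio is arbitrarily close to $1$. By residual finiteness they have covers of arbitrarily large injectivity radius, and the ratio does not increase in covers. So $c_-=1$. Theorem~\ref{thm:main} gives $c_+>1$. Subdividing the Voronoi cells of a maximal separated set gives $c_+<\infty$; see \cite[\S1]{FFM}.
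\end{proof}

\subsection{The fixed price question for simplicial volume}

To a closed oriented manifold $M$ and a probability measure preserving action $\alpha$ of $\pi_1(M)$ one associates the \emph{$\alpha$--parametrised simplicial volume} $|M|^\alpha$. It is the infimal norm of a fundamental cycle whose coefficients are bounded integer valued functions on the probability space \cite{LP,FLPS}. We use three results of \cite{FLPS}.
\begin{enumerate}
\item[(i)] If the tower $(M_j)$ has degrees $d_j$ over $M$, and $\alpha$ is the action on the inverse limit of the sets $\pi_1(M)/\pi_1(M_j)$, then $|M|^\alpha=\lim\|M_j\|_\Z/d_j$ \cite[Theorem~2.6]{FLPS}.
\item[(ii)] If $M$ is a closed hyperbolic 3--manifold, then the infimum of $\|M'\|_\Z/d$ over all finite covers $M'\to M$, where $d$ is the degree, equals $\|M\|$ \cite[Theorem~1.7]{FLPS}.
\item[(iii)] Non-trivial Bernoulli shifts maximise $|M|^\alpha$ among essentially free actions \cite[\S3]{FLPS}.
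\end{enumerate}
Question~1.13 of \cite{FLPS} asks whether, for aspherical $M$, all essentially free actions give the same value.

\begin{corollary}[Failure of fixed price]
Let $M$ be a closed hyperbolic 3--manifold. Then $M$ has exhaustive towers $(M_j)$ and $(M_j')$, of degrees $d_j$ and $d_j'$, with
$$\lim_{j\to\infty}\frac{\|M_j\|_\Z}{d_j}\ >\ \|M\|\ =\ \lim_{j\to\infty}\frac{\|M_j'\|_\Z}{d_j'} .$$
Consequently $\pi_1(M)$ has free ergodic actions $\alpha$ and $\alpha'$ with $|M|^\alpha>|M|^{\alpha'}=\|M\|$. The value on every non-trivial Bernoulli shift also exceeds $\|M\|$.
\end{corollary}

\begin{proof}
Take $(M_j)$ from Theorem~\ref{thm:main}. Let $M_j'$ correspond to the intersection of all subgroups of $\pi_1(M)$ of index at most $j$. This tower is exhaustive by residual finiteness, and each finite cover of $M$ is covered by some $M_j'$. So its limit is $\|M\|$ by (ii). The action associated with an exhaustive tower is free and ergodic. The remaining assertions follow from (i) and (iii).
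\end{proof}

Our argument does not apply to regular covers. The proof of Lemma~\ref{lem:tower}(3) needs the number of available lifts to exceed the number of labellings, and there are too few regular lifts for this.

\begin{question}
Can the tower in Theorem~\ref{thm:main} be chosen to consist of regular covers of $M$? Do the congruence covers of a closed arithmetic hyperbolic 3--manifold stay a definite factor above the volume bound?
\end{question}

\end{document}
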